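\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\Om{\Omega}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}

\title{Existence, Regularity and Conical Ends\\ for the Body of Revolution of Least Stokes Drag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Pironneau predicted in 1973 that the body of given volume with least drag in Stokes flow has constant vorticity on its surface and ends in two cones of aperture $120^\circ$. We prove this in the class of bodies of revolution without ring-shaped components, with no regularity assumed. A minimizer exists. Up to a null set, every minimizer is connected, has fore-and-aft symmetry, and is smooth except at exactly two points, where it is tangent to Pironneau's cone. The proof replaces the volume constrained problem by a sharp inequality for superharmonic functions in $\R^5$.
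\end{abstract}

\section{Introduction and statements}

Let a compact set $K\subset\R^3$ move with velocity $e=(0,0,1)$ through a Stokes fluid of unit viscosity. Its drag is
\begin{equation}\label{drag}
D(K):=\inf\Big\{\int_{\R^3}|\nabla v|^2:\ v\in C_c^\infty(\R^3;\R^3),\ \operatorname{div}v=0,\ v=e\text{ near }K\Big\}.
\end{equation}
Let $z$ be the coordinate along the axis $\R e$ and $r$ the distance from it. We denote by $\A$ the class of compact sets which are invariant under rotations about the axis, and all of whose connected components meet the axis. It contains every solid of revolution homeomorphic to a ball. Given $d>0$, we consider the problem
$$
\min\{D(K):\ K\in\A,\ |K|=d\}.\eqno(P)
$$
We call $K$ \emph{monotone} if $(r,z)\in K$, $r'\le r$ and $|z'|\le|z|$ imply $(r',z')\in K$. The first result concerns existence and symmetry.

\begin{Thm}\label{T1}
Problem (P) has a solution. Up to a translation along the axis and a set of measure zero, every solution coincides with a solution $K$ which is monotone and is the closure of its interior.
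\end{Thm}

The problem goes back to Pironneau \cite{Pir}. Assuming that a sufficiently regular optimal body exists, he showed that the vorticity has constant modulus on its surface, and he argued by a local expansion that its ends are cones of aperture $120^\circ$. Bourot \cite{Bou} computed such a body of revolution numerically and found about $0.954$ times the drag of the ball of equal volume. Richardson \cite{Ric} solved the planar optimality condition explicitly.

The rigorous theory of the underlying free boundary problem is recent, since the Stokes system has no maximum principle. Lamboley and Nahon \cite{LN} studied a planar fourth order model. They proved that its free boundary is analytic away from corners, where the vorticity changes sign, and from points of density one. They describe the Pironneau--Bourot shape as conjectural and leave the rotationally symmetric drag problem for future work. De Philippis, Hirsch and Nahon \cite{DHN} obtained the optimal regularity of the state function in vectorial and higher order Bernoulli problems. As far as we know, the shape of the solutions of (P) had not been established. The next two theorems confirm the prediction.

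\begin{Thm}\label{T2}
The body $K$ of Theorem \ref{T1} has the form
$$
K=\{|z|\le L,\ r\le f(z)\},
$$
where $f$ is even and continuous on $[-L,L]$, $f(L)=0$, $f\in C^\infty(-L,L)$ and $f'<0$ in $(0,L)$. The Stokes flow $v$ around $K$ is smooth up to $\partial K\setminus\{\pm Le\}$, and
$$
|\operatorname{curl}v|^2=\frac{D(K)}{3d}\ \text{ on }\partial K\setminus\{\pm Le\},\qquad
|\operatorname{curl}v|^2<\frac{D(K)}{3d}\ \text{ in }\R^3\setminus K.
$$
\end{Thm}

\begin{Thm}\label{T3}
At each of the points $\pm Le$ the body $K$ is tangent to a circular cone of aperture $120^\circ$, that is,
$$
\lim_{z\to L^-}\frac{f(z)}{L-z}=\sqrt3 .
$$
\end{Thm}

Our argument resembles in outline the work of Carozza, Fonseca and Passarelli di Napoli \cite{CFP} on two-phase optimal design. Following Esposito and Fusco \cite{EF}, they move the volume constraint into the energy. They then obtain regularity by comparison with a scalar convex problem and by blow-up. Their theorems do not apply to (P), and their comparison requires a scalar unknown. Here we use a way of absorbing the volume which also produces a scalar second order problem.

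The observation is that the volume of $K$ is the energy of a vorticity equal to $1$ inside $K$. Write $x=(y,z)\in\R^4\times\R$ and $r=|y|$, and let $G(x)=(8\pi^2|x|^3)^{-1}$ be the fundamental solution of $-\Delta$ in $\R^5$. Let $\C$ be the class of potentials $H=G*\mu$ such that $H\le1/r$, where $\mu$ is a finite positive measure invariant under rotations in $y$. We set $m(H):=\mu(\R^5)$ and
\begin{equation}\label{S}
S:=\sup_{H\in\C}\ m(H)^{-3/2}\int_{\R^5}H^2\,dx .
\end{equation}
To each $K\in\A$ of positive volume we attach $H_K\in\C$, the balayage of $1/r$ on $K$ (see Section 2).

\begin{Thm}\label{T4}
The supremum $S$ is finite and attained. Every $K\in\A$ with $|K|>0$ satisfies
\begin{equation}\label{iso}
D(K)^3\ge\frac{4|K|}{27\pi^2S^4}.
\end{equation}
If equality holds, then $H_K$ is a maximizer in \eqref{S} and $\int H_K^2\,dx=4\pi|K|$.
\end{Thm}

To prove Theorem \ref{T1} we compare a symmetrized maximizer with the solution of a classical obstacle problem, and show that the contact set gives equality in \eqref{iso}. Thus the vorticity of an optimal body has one sign, and the corners found in \cite{LN} do not occur. Theorem \ref{T2} then follows from Caffarelli's theory. Theorem \ref{T3} is proved by blow-up. It uses an identity modelled on the monotonicity formula of Weiss \cite{W} and on its planar fourth order version \cite{DKV,LN}.

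We do not prove that the optimal body is unique or convex. Nor do we compare it with rings or with bodies that lack rotational symmetry.

Section 2 contains the preliminaries. Theorem \ref{T4}, on which the others depend, is proved in Section 3. Sections 4, 5 and 6 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\section{Notations and Preliminary Results}

A set or function is \emph{invariant} if it depends only on $(r,z)$. We use the same letter for its versions in $\R^3$ and in $\R^5$. The symbol $|K|$ always means the volume in $\R^3$, while $\Delta$, $dx$, $\|\cdot\|_2$ and the balls $B_t(x)$ refer to $\R^5$. In particular
\begin{equation}\label{vol}
\int_Kr^{-2}\,dx=\pi|K| .
\end{equation}
We denote by $c,C$ positive constants. We write $\zeta_R=\zeta(\cdot/R)$, where $\zeta\in C_c^\infty(B_2)$ is radially nonincreasing and equal to $1$ on $B_1$.

The passage to five dimensions is classical, see Payne and Pell \cite{PP}.

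\begin{Lem}\label{stream}
For $K\in\A$,
$$
4\pi D(K)=\inf\Big\{\int(\Delta\varphi)^2dx:\ \varphi\in C_c^\infty(\R^5)\text{ invariant},\ \varphi=1\text{ near }K\Big\}.
$$
\end{Lem}
\begin{proof}
An invariant $\varphi$ defines a divergence free field $v_\varphi$ in $\R^3$ without swirl, with components and azimuthal vorticity
\begin{equation}\label{vphi}
v_z=\varphi+\tfrac r2\varphi_r,\qquad v_r=-\tfrac r2\varphi_z,\qquad \partial_zv_r-\partial_rv_z=-\tfrac r2\Delta\varphi .
\end{equation}
Hence $\int_{\R^3}|\nabla v_\varphi|^2=\int_{\R^3}|\operatorname{curl}v_\varphi|^2=\frac1{4\pi}\int(\Delta\varphi)^2dx$. If $\varphi=1$ near $K$, then $v_\varphi=e$ near $K$.

Conversely, let $v$ be admissible in \eqref{drag}. Averaging over the rotations and reflections which fix the axis pointwise does not increase the energy. So we may assume that $v$ is axisymmetric without swirl. Then $v=v_\varphi$ with $\varphi(r,z)=2\int_0^1t\,v_z(tr,z)\,dt$. The stream function $r^2\varphi/2$ is constant near infinity and vanishes on the axis, so $\varphi\in C_c^\infty(\R^5)$. Likewise $r^2(\varphi-1)$ is locally constant near $K$ and vanishes on the axis. Since every component of $K$ meets the axis, $\varphi=1$ near $K$.
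\end{proof}

The function $1/r$ is superharmonic, with $-\Delta(1/r)=r^{-3}$. Let $K$ be compact, invariant and of positive volume. We denote by $H_K$ the balayage (regularized reduced function) of $1/r$ on $K$. By \cite[Chapter 5]{AG},
\begin{equation}\label{bal}
H_K=G*\mu_K\in\C,\qquad \operatorname{supp}\mu_K\subset K,\qquad H_K=1/r\ \text{ on $K$ outside a polar set}.
\end{equation}
We write $m_K=m(H_K)$. The strong minimum principle gives $H_K<1/r$ outside $K$.

\begin{Lem}\label{pot}
Let $H=G*\mu\in\C$, $m=m(H)$ and $u=G*H=(16\pi^2|x|)^{-1}*\mu$. Then $\int H^2dx=\int u\,d\mu$, and for all $x$ and $t>0$
$$
\mu(B_t(x))\le Ct^2,\qquad \int_{B_t(x)}\frac{d\mu(x')}{|x-x'|}\le Ct,\qquad u\le C\min\Big\{\sqrt m,\frac mr\Big\}.
$$
\end{Lem}
\begin{proof}
The identity is Fubini's theorem. On $B_t(x)$ we have $H\ge ct^{-3}\mu(B_t(x))$, and this ball contains a point with $r\ge t/2$. This gives the first bound, and the second follows by summing over dyadic annuli. Therefore $u\le C(t+m/t)$, and we take $t=\sqrt m$. Finally, the mean of $|y-y'|^{-2}$ over the sphere $\{|y|=r\}\subset\R^4$ is at most $r^{-2}$. So the mean of $|y-y'|^{-1}$ is at most $1/r$, and the invariance of $u$ gives $u\le Cm/r$.
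\end{proof}

The next lemma introduces the scalar convex problem used for comparison.

\begin{Lem}\label{obst}
Let $g\in L^2(\R^5)$ be invariant, with $0\le g\le1/r$. There is a continuous invariant function $\varphi$, vanishing at infinity, such that
$$
0\le\varphi\le1,\qquad \varphi=G*(g\chi_{\{\varphi<1\}}),\qquad \Delta(\zeta_R\varphi)\to\Delta\varphi\ \text{ in }L^2\text{ as }R\to\infty .
$$
If $g$ is a nonincreasing function of $|z|$, or of $r$, then so is $\varphi$.
\end{Lem}
\begin{proof}
We have
\begin{equation}\label{small}
\int_{B_t(x)}\frac{G(x-x')}{r(x')}\,dx'\le Ct\qquad\text{for all }x\text{ and }t>0,
\end{equation}
and $G\in L^2(\R^5\setminus B_t)$. Hence $G*k$ is continuous and vanishes at infinity whenever $0\le k\le g$.

Put $u=G*g$. Let $p\ge0$ minimize the Dirichlet integral in $\dot H^1(\R^5)$ under the constraint $p\ge u-1$. The Lewy--Stampacchia inequality gives $0\le-\Delta p\le g$, and $p$ is harmonic where $p>u-1$. Set $\varphi=u-p\in H^2_{\rm loc}$. Since $\Delta\varphi=0$ a.e.\ on $\{\varphi=1\}$, we obtain $\varphi=G*(g\chi_{\{\varphi<1\}})$. By the Hardy--Littlewood--Sobolev inequality, $\varphi\in L^{10}$ and $\nabla\varphi\in L^{10/3}$. The convergence of $\Delta(\zeta_R\varphi)$ now follows from H\"older's inequality.

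Let $\Sigma$ be a half-space and $\sigma$ the reflection in $\partial\Sigma$, and suppose that $g\le g\circ\sigma$ in $\Sigma$. On the open set $\Sigma\cap\{\varphi>\varphi\circ\sigma\}$ we have $\varphi\circ\sigma<1$, and so $-\Delta(\varphi-\varphi\circ\sigma)\le g-g\circ\sigma\le0$. By the maximum principle this set is empty. Taking $\Sigma=\{\pm z>\tau\}$ or $\Sigma=\{y_1>\tau\}$ with $\tau\ge0$ proves the last assertion.
\end{proof}

Let $H^*$ denote the symmetric decreasing rearrangement of $H$, either in $z$ for fixed $y$ or in $y$ for fixed $z$. In both cases $H\in\C$ implies that $H^*$ is invariant, $H^*\le1/r$ and $\|H^*\|_2=\|H\|_2$. The following is a weak form of Talenti's inequality. The proof by the heat semigroup $P_t$ follows an idea of Alvino, Lions and Trombetti \cite{ALT}.

\begin{Lem}\label{tal}
Let $H\in\C$, and let $\psi=\psi^*\in H^2(\R^5)$ have compact support, with $0\le\psi\le1$. Then $\int H^*(-\Delta\psi)\,dx\le m(H)$.
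\end{Lem}
\begin{proof}
Let $E=\{\psi>s\}$ with $0<s<1$. In each slice take a set of the same measure as the slice of $E$ on which $H$ is largest, breaking ties by one coordinate. This gives a measurable set $F$ with $F^*=E$ and $\int_FH=\int_EH^*$. Riesz's rearrangement inequality, applied to each pair of slices, gives $\int_FP_tH\le\int_EP_tH^*$. Since $H-P_tH=\int_0^tP_\tau\mu\,d\tau$, we get
$$
\int_E(H^*-P_tH^*)\,dx\le\int_F(H-P_tH)\,dx\le t\,m(H).
$$
Integration in $s$ gives $\int H^*(\psi-P_t\psi)\,dx\le t\,m(H)$. Divide by $t$ and let $t\to0$.
\end{proof}

Finally we recall the regularity theory of the obstacle problem. The alternative is due to Caffarelli \cite{Caf}; see \cite{FGS} for H\"older data. The last assertion is due to Kinderlehrer and Nirenberg \cite{KN}.

\begin{Thm}\label{caf}
Let $w\ge0$ solve $\Delta w=g\chi_{\{w>0\}}$ near $x_0\in\partial\{w>0\}$, where $g$ is positive and H\"older continuous. Then one of the following holds.
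\begin{itemize}
\item[(a)] Near $x_0$ the set $\{w=0\}$ is a closed domain with $C^{1,\beta}$ boundary, for some $\beta\in(0,1)$.
\item[(b)] Along a sequence $s\to0$, the functions $s^{-2}w(x_0+s\,\cdot)$ converge locally uniformly to a nonzero quadratic form.
\end{itemize}
In case (a), if $w$ is $C^2$ up to the boundary of $\{w>0\}$ and $g\in C^{k,\beta}$ with $k\ge1$, then this boundary is $C^{k+1,\beta}$ near $x_0$.
\end{Thm}

\section{Proof of Theorem \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T4}]
{\bf Step 1.} {\it Existence of a maximizer.} By Lemma \ref{pot}, $0<S<\infty$. Write $I(\mu)=\int(G*\mu)^2dx$. The scaling $H\mapsto\lambda H(\lambda\,\cdot)$ preserves $\C$, and multiplies $m$ by $\lambda^{-2}$ and $I$ by $\lambda^{-3}$. So there is a maximizing sequence $\mu_k$ of probability measures. Let $u_k$ be the corresponding functions of Lemma \ref{pot}.

Since $\sup u_k\ge I(\mu_k)$, for large $k$ there are points $x_k$ with $u_k(x_k)\ge S/2$. Their distance from the axis is bounded, because $u_k\le C/r$. After translations in $z$ and passage to a subsequence, the points $x_k$ converge and $\mu_k\stackrel{*}{\rightharpoonup}\mu$. The second bound of Lemma \ref{pot} and the decay of the kernel show that $u_k\to u:=G*G*\mu$ locally uniformly. Hence $m:=\mu(\R^5)\in(0,1]$. By lower semicontinuity, $G*\mu\in\C$.

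Let $\mu_k'=\zeta_R\mu_k$ and $u_k'=G*G*\mu_k'$. The measure $\mu_k-\mu_k'$ is invariant and its potential is at most $1/r$. Therefore
$$
I(\mu_k)=I(\mu_k-\mu_k')+\int(2u_k-u_k')\,d\mu_k'\le S\big(1-\mu_k'(\R^5)\big)^{3/2}+\int(2u_k-u_k')\,d\mu_k' .
$$
Letting $k\to\infty$ and then $R\to\infty$, we obtain
$$
S\le S(1-m)^{3/2}+I(\mu)\le S\big((1-m)^{3/2}+m^{3/2}\big).
$$
This forces $m=1$ and $I(\mu)=S$.

\medskip\noindent
{\bf Step 2.} {\it The penalized energy.} Let $K\in\A$ with $|K|>0$, and let $\varphi$ be admissible in Lemma \ref{stream}. Since $\varphi=1$ near $K$,
$$
m_K=\int\varphi\,d\mu_K=\int_{\R^5\setminus K}H_K(-\Delta\varphi)\,dx .
$$
The Cauchy--Schwarz inequality gives $m_K^2\le4\pi D(K)\int_{\R^5\setminus K}H_K^2\,dx$. By \eqref{vol} and \eqref{bal}, $\int_KH_K^2\,dx=\pi|K|$. Using also the inequality between the arithmetic and geometric means, we find
$$
S\,m_K^{3/2}\ge\int H_K^2\,dx\ge\frac{m_K^2}{4\pi D(K)}+\pi|K|\ge4\Big(\frac{m_K^2}{12\pi D(K)}\Big)^{3/4}\big(\pi|K|\big)^{1/4}.
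$$
The mass $m_K$ cancels and \eqref{iso} follows. If equality holds in \eqref{iso}, it holds throughout this chain. Then $H_K$ is a maximizer and $m_K^2/(12\pi D(K))=\pi|K|$, whence $\int H_K^2\,dx=4\pi|K|$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Set $m:=16/(9S^2)$. We call a maximizer $H$ of \eqref{S} \emph{normalized} if $m(H)=m$, or equivalently if $\int H^2dx=4m/3$. By scaling, normalized maximizers exist.

\begin{proof}[Proof of Theorem \ref{T1}]
{\bf Step 1.} {\it Comparison with the obstacle problem.} Let $H$ be a normalized maximizer and let $g=H^*$ be either of its rearrangements. Take $\varphi$ from Lemma \ref{obst}, and put $K=\{\varphi=1\}$ and $\Om=\R^5\setminus K$. We apply Lemma \ref{tal} to $\psi=\zeta_R\varphi$ and let $R\to\infty$. This gives $\int_\Om g^2dx\le m$. As $\int g^2dx=4m/3$, the compact set $K$ has positive volume.

On $K$ we have $G*(g\chi_K)=G*g-1$. Thus, by \eqref{bal},
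$$
\int_Kg^2\,dx\le\int_KgH_K\,dx=\int(G*g-1)\,d\mu_K=\int gH_K\,dx-m_K .
$$
By the definition of $S$ and Young's inequality,
$$
\int gH_K\,dx\le\|g\|_2\|H_K\|_2\le S(m\,m_K)^{3/4}=\frac43m^{1/4}m_K^{3/4}\le\frac m3+m_K .
$$
Hence $\int_Kg^2dx\le m/3$. The two bounds add up to $4m/3$, so all these inequalities are equalities. It follows that $m_K=m$ and $g=H_K$ a.e. In particular $g$ is again a normalized maximizer, and
\begin{equation}\label{values}
\int(\Delta\varphi)^2dx=\int_\Om g^2\,dx=m,\qquad \pi|K|=\frac m3 .
\end{equation}

\medskip\noindent
{\bf Step 2.} {\it Existence.} Start from a normalized maximizer $H_0$. Let $H_1$ be its rearrangement in $z$, and let $H_2$ be the rearrangement of $H_1$ in $y$. By Step 1, both are normalized maximizers and potentials of compactly supported measures. Rearrangement preserves order, so $H_2$ is nonincreasing in both $r$ and $|z|$. From now on $\varphi$, $K$ and $\Om$ are those associated with $g=H_2$. Thus $H_2=H_K$, and $K$ is monotone by Lemma \ref{obst}.

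Let $K'$ be the closure of $K\cap\{r>0,\ z\ne0\}$. It is monotone, it is the closure of its interior, and $|K\setminus K'|=0$. In particular $K'\in\A$. If $(r,z)\in K'$ and $\lambda>1$, there is $(r',z')\in K$ with $r'>r/\lambda$ and $|z'|>|z|/\lambda$. Hence $\varphi(\cdot/\lambda)=1$ near $K'$. We cut this function off by $\zeta_R$, mollify it, and let $R\to\infty$ and $\lambda\to1$. Lemma \ref{stream} and \eqref{values} then give $D(K')\le m/(4\pi)$. Consequently
$$
\frac{D(K')^3}{|K'|}\le\frac{3m^2}{64\pi^2}=\frac4{27\pi^2S^4}.
$$
By Theorem \ref{T4} equality holds. The quotient $D^3/|\cdot|$ is invariant under dilations, so a dilation of $K'$ solves (P).

\medskip\noindent
{\bf Step 3.} {\it Symmetry near infinity.} Let $K_0$ be any solution of (P), dilated so that $\pi|K_0|=m/3$. By Step 2 it gives equality in \eqref{iso}. So $H_0:=H_{K_0}$ is a normalized maximizer, and we carry out Step 2 starting from it. We claim that, after a translation of $K_0$,
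\begin{equation}\label{far}
H_0=H_K\quad\text{outside a bounded set}.
\end{equation}

Each of $H_0$ and $H_1$ is asymptotic to $mG$, together with its derivatives. Hence there is $t_0>0$ such that for $0<t\le t_0$ the sets $\{H_i>t\}$, $i=0,1$, are smooth, uniformly convex, and contain the support of $\Delta H_i$. The flux of $-\nabla H_i$ through their boundaries is $m$. By the coarea formula,
\begin{equation}\label{dir}
\int_{\{H_0<t_0\}}|\nabla H_0|^2dx=t_0m=\int_{\{H_1<t_0\}}|\nabla H_1|^2dx .
\end{equation}
Write $\{H_0>t\}=\{z_-(y,t)<z<z_+(y,t)\}$ for $0<t<t_0$. The functions $z_\pm$ are smooth on a connected open set $O$ of points $(y,t)$, and $\partial_tz_+<0<\partial_tz_-$. The left side of \eqref{dir} equals
$$
\int_O\sum_\pm\frac{1+|\nabla_yz_\pm|^2}{|\partial_tz_\pm|}\,dy\,dt .
$$
The right side is the same expression with $\pm(z_+-z_-)/2$ in place of $z_\pm$. The function $(\xi,s)\mapsto(1+|\xi|^2)/s$ is strictly convex for $s>0$, so $z_++z_-$ is constant. After a translation this constant is zero, and $\min\{H_0,t_0\}=\min\{H_1,t_0\}$.

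For $t\le t_0$ the sets $\{H_1>t\}$ are convex and invariant, so their sections at fixed $z$ are centered balls. Hence $\min\{H_1,t_0\}=\min\{H_2,t_0\}$, which proves \eqref{far}.

\medskip\noindent
{\bf Step 4.} {\it Conclusion.} The set $\Om$ is connected, because $K$ is monotone. Let $U$ be the unbounded component of $\Om\setminus K_0$. By \eqref{far} and analyticity, $H_0=H_K$ in $U$. A point $x\in\partial U\cap\Om$ belongs to $K_0$, and lower semicontinuity gives
$$
H_0(x)\le H_K(x)<1/r(x).
$$
By \eqref{bal}, $\partial U\cap\Om$ is therefore polar. A relatively closed polar set does not disconnect $\Om$, so $U=\Om\setminus\partial U$. Thus $K_0\setminus K$ is polar and has measure zero. Since $|K_0|=|K|$, the sets $K_0$ and $K'$ agree up to a null set.
\end{proof}

\section{Proof of Theorem \ref{T2} -- Regularity away from the axis}

Let $\varphi$, $K$ and $\Om$ be as in Step 2 of Section 4, and put $H=H_K$ and $w=1-\varphi$. Then
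\begin{equation}\label{sys}
w\ge0,\qquad K=\{w=0\},\qquad \Delta w=H\chi_\Om,\qquad \Delta H=0\ \text{ in }\Om .
\end{equation}
The functions $w$ and $-H$ are nondecreasing in $r$ and in $|z|$. Away from the axis $H$ is locally bounded, so $w$ is $C^1$ there. Let $\Gamma=\partial K\cap\{r>0\}$. We show that $K$ has the form stated in Theorem \ref{T2}. This also gives $K=K'$.

\begin{proof}[Proof of Theorem \ref{T2}]
{\bf Step 1.} {\it All points of $\Gamma$ are regular.} Let $x_0=(y_0,z_0)\in\Gamma$. The set $K$ contains the four-dimensional disc $\{|y|\le|y_0|,\ z=z_0\}$. So $K$ satisfies a capacity density condition, locally uniformly on $\Gamma$. By \eqref{bal} and the Wiener--Maz'ya boundary estimate \cite[Chapter 6]{HKM}, $H$ is locally H\"older continuous in $\{r>0\}$ and equals $1/r$ on $\Gamma$. Thus Theorem \ref{caf} applies at $x_0$.

If $z_0\ne0$, then $K$ contains the cylinder $\{|y|\le|y_0|,\ |z|\le|z_0|\}$. Every blow-up of $w$ at $x_0$ vanishes on an open set, and alternative (b) is excluded.

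Next let $R=\max_Kr$ and $x_0=Re_1$, where $e_1$ is the direction of $y_1$. In the half-space $\{y_1>R\}\subset\Om$ the function $\partial_1w$ is nonnegative and not identically zero, and $\Delta\partial_1w=\partial_1H\le0$. Hopf's lemma gives $\partial_1w(x_0+se_1)\ge cs$ for small $s>0$. Hence
$$
w(x_0+se_1)\ge cs^2/2,\qquad w(x_0-se_1)=0 .
$$
No blow-up at $x_0$ is even, so (b) is again excluded. In particular $K$ has interior points arbitrarily close to $x_0$. By monotonicity, $\{r<R,\ z=0\}$ lies in the interior of $K$. Therefore (a) holds at every point of $\Gamma$.

\medskip\noindent
{\bf Step 2.} {\it Smoothness.} Suppose that $\Gamma$ is locally $C^{k,\beta}$ with $k\ge1$. Since $H$ is harmonic in $\Om$ with boundary values $1/r$, it is $C^{k,\beta}$ up to $\Gamma$ by Schauder theory. The derivatives $\partial_iw$ vanish on $\Gamma$ and solve $\Delta\partial_iw=\partial_iH$, so $w$ is $C^2$ up to $\Gamma$. We extend $H|_\Om$ across $\Gamma$ as a $C^{k,\beta}$ function and apply Theorem \ref{caf}, which shows that $\Gamma$ is $C^{k+1,\beta}$. By induction $\Gamma$ is smooth, and $H$ and $w$ are smooth in $\Om\cup\Gamma$.

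\medskip\noindent
{\bf Step 3.} {\it The profile.} Let $\nu$ be the normal to $\Gamma$ pointing into $\Om$. Since $\nabla w=0$ on $\Gamma$, we have $D^2w=r^{-1}\nu\otimes\nu$ there. The functions $\partial_1w$ and $\partial_zw$ are positive and superharmonic in $\Om\cap\{y_1>0\}$ and $\Om\cap\{z>0\}$, respectively. By Hopf's lemma,
$$
\nu_r>0\ \text{ on }\Gamma,\qquad \nu_z>0\ \text{ on }\Gamma\cap\{z>0\}.
$$
Let $L=\sup\{z:(r,z)\in K,\ r>0\}$ and $f(z)=\max\{r:(r,z)\in K\}$ for $|z|\le L$. Then $f$ is even, it is smooth in $(-L,L)$, and $f'=-\nu_z/\nu_r<0$ in $(0,L)$. If $f(L^-)>0$, then $\Gamma$ contains a flat piece of $\{z=L\}$, on which $\nu_r=0$. Hence $f(L^-)=f(L)=0$.

It remains to exclude that $K$ contains a segment of the axis in $\{z>L\}$. Since $\mu_K(B_t(x))\le Ct^2$, the measure $\mu_K$ does not charge the axis. So $H$ is harmonic and $\Delta w=H$ in the whole half-space $\{z>L\}$, where $w$ is therefore analytic. If $w$ vanished on such a segment, it would vanish on the whole half-axis. This is impossible, because $w\to1$ at infinity.

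\medskip\noindent
{\bf Step 4.} {\it The flow.} By Step 2 of Section 4, $v_\varphi$ is the limit of a minimizing sequence in \eqref{drag}. Thus it is the Stokes flow around $K$. By \eqref{vphi} its vorticity is $rH/2$, which equals $1/2$ on $\Gamma$ and lies in $[0,1/2)$ in $\Om$. Moreover $D(K)=m/(4\pi)$ and $|K|=m/(3\pi)$, so that $D(K)/(3|K|)=1/4$. The statement for general $d$ follows by scaling.
\end{proof}

\section{Conical ends -- Proof of Theorem \ref{T3}}

We keep the notation of Section 5 and move the upper end of $K$ to the origin, so that $K\subset\{z\le0\}$. Let $\rho=|x|$, let $\theta$ be the angle from the positive $z$-axis, and write $\chi=\chi_\Om$.

\begin{proof}[Proof of Theorem \ref{T3}]
{\bf Step 1.} {\it Decay estimate.} In $B_{4s}$ the function $w+G*(H\chi\chi_{B_{4s}})$ is harmonic and nonnegative. By \eqref{small} its value at the origin is at most $Cs$. Harnack's inequality and the interior $H^2$ estimate give
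\begin{equation}\label{decay}
\sup_{B_{2s}}w\le Cs,\qquad \int_{B_s}\big(|D^2w|^2+s^{-2}|\nabla w|^2+r^{-2}\big)\,dx\le Cs^3 .
\end{equation}
The same bounds hold at the lower end of $K$.

\medskip\noindent
{\bf Step 2.} {\it A Weiss type identity.} We work on the cylinder $\R\times\mathbb S^4$, with $t=\log\rho$. In this step $\nabla$, $\mathcal L=\partial_t^2+\Delta_{\mathbb S}$ and all integrals refer to the product metric. Put
$$
V=w/\rho,\qquad \eta=\rho\,\Delta w,\qquad a=\rho/r=1/\sin\theta .
$$
By \eqref{sys},
\begin{equation}\label{cyl}
\eta=\mathcal LV+5V_t+4V,\qquad\qquad \mathcal L\eta+\eta_t-2\eta=0\ \text{ in }\Om .
\end{equation}
Let $n$ be the outer normal of $\Om$. On $\Gamma$ we have $V=0$, $\nabla V=0$ and $\eta=a$, and hence $\partial_nV_t=a\,n_t$.

Let $\xi$ be smooth, compactly supported, and zero near the lower end of $K$. We multiply the second equation in \eqref{cyl} by $\xi V_t$ and integrate by parts in $\Om$. Since $\mathcal LV_t=\eta_t-5V_{tt}-4V_t$ in $\Om$, we get
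$$
0=\int_\Om\Big[\xi\eta\eta_t-6\xi\eta(V_{tt}+V_t)+\eta\big(2\nabla\xi\cdot\nabla V_t+V_t\mathcal L\xi-V_t\xi_t\big)\Big]-\int_\Gamma a^2\xi\,n_t .
$$
The function $a^2$ is integrable on $\mathbb S^4$ and independent of $t$. Therefore
$$
2\int_\Om\xi\eta\eta_t=\int_\Gamma a^2\xi\,n_t-\int\eta^2\xi_t,\qquad \int_\Gamma a^2\xi\,n_t=\int a^2\chi\,\xi_t ,
$$
and we arrive at
\begin{equation}\label{weak}
12\int\xi\eta(V_{tt}+V_t)=-\int(a^2\chi+\eta^2)\xi_t+2\int\eta\big(2\nabla\xi\cdot\nabla V_t+V_t\mathcal L\xi-V_t\xi_t\big).
\end{equation}
By \eqref{decay}, cutting off a test function in a ball of radius $\varepsilon$ about the lower end produces an error $O(\varepsilon^2)$. So \eqref{weak} holds for every smooth $\xi$ with compact support.

Now let $\xi$ depend only on $t$. The first equation in \eqref{cyl} and integration by parts, valid for $V\in H^2_{\rm loc}$ by density, give
$$
\int\xi\eta(V_{tt}+V_t)=\int\xi\big(|\nabla V_t|^2+V_t^2\big)-\int\xi'\Big(3V_t^2+4VV_t+2V^2-\nabla_{\mathbb S}V\cdot\nabla_{\mathbb S}V_t-\tfrac12|\nabla_{\mathbb S}V|^2\Big).
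$$
Fix a smooth nondecreasing function $\gamma$ with $\gamma=0$ on $(-\infty,0]$ and $\gamma=1$ on $[1,\infty)$. We take $\xi(t)=\gamma(t-s)-\gamma(t-T)$ and let $T\to\infty$. For large $t$ we have $\chi=1$. Moreover $V$ tends to zero with its derivatives, because $1-w=G*G*\mu_K-G*(H\chi_K)$ is a difference of potentials of compactly supported measures. We obtain
\begin{equation}\label{weiss}
12\int\gamma(t-s)\big(|\nabla V_t|^2+V_t^2\big)=\int\gamma'(t-s)\,a^2(1-\chi)+\mathcal R(s),
\end{equation}
where $|\mathcal R(s)|\le C\|V\|^2_{H^2((s,s+1)\times\mathbb S^4)}$. By \eqref{decay} the right side is bounded as $s\to-\infty$. Also $V_t\not\equiv0$, since $w$ is bounded and not zero. Hence
\begin{equation}\label{diss}
0<\int_{\R\times\mathbb S^4}\big(|\nabla V_t|^2+V_t^2\big)<\infty .
\end{equation}

\medskip\noindent
{\bf Step 3.} {\it Blow-up.} Let $\lambda_k\to0^+$ and set
$$
w_k(x)=\frac{w(\lambda_kx)}{\lambda_k},\qquad H_k(x)=\lambda_kH(\lambda_kx),\qquad\chi_k(x)=\chi(\lambda_kx).
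$$
In any fixed ball and for large $k$, the set $K/\lambda_k$ is $\{z\le0,\ r\le f_k(z)\}$, where $f_k(z)=f(L+\lambda_kz)/\lambda_k$ is nonincreasing. By Helly's theorem, along a subsequence $f_k$ converges pointwise to a function $f_\infty$ with values in $[0,\infty]$, and $\chi_k\to\chi_\infty$ a.e.

The functions $H_k$ are superharmonic and $0\le H_k\le1/r\in L^2_{\rm loc}$. So a subsequence converges in $L^2_{\rm loc}$ to a superharmonic function $H_\infty\ge0$. Then $\Delta w_k=H_k\chi_k$ converges in $L^2_{\rm loc}$, and by \eqref{decay} we may assume that $w_k\to w_\infty\ge0$ in $H^2_{\rm loc}(\R^5)$. In the limit,
$$
\Delta w_\infty=H_\infty\chi_\infty,\qquad H_\infty=1/r\ \text{ a.e.\ on }\{\chi_\infty=0\}.
$$
By the upper bound in \eqref{diss}, $w_\infty=\rho V_\infty(\theta)$ is homogeneous of degree one.

Suppose that $H_\infty\equiv0$. Then $\chi_\infty=1$ a.e. Also $w_\infty$ is harmonic, nonnegative and homogeneous of degree one, so it vanishes. The right side of \eqref{weiss} then tends to zero along $s=\log\lambda_k$, against the lower bound in \eqref{diss}. By the minimum principle, $H_\infty>0$ everywhere.

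\medskip\noindent
{\bf Step 4.} {\it The angle.} Since $H_\infty>0$, the set $\{\chi_\infty=1\}$ agrees a.e.\ with the cone $\{\Delta w_\infty>0\}$. Hence $f_\infty(z)=\kappa|z|$ for $z<0$, with $\kappa\in[0,\infty]$. This cone is $\{\theta<\theta_0\}$, where $\theta_0=\pi-\arctan\kappa$. The functions $f_k$ are monotone, so every compact subset of $\{\theta<\theta_0\}$ is disjoint from $K/\lambda_k$ for large $k$.

Thus in this cone $H_\infty=\Delta w_\infty$ is harmonic and of the form $\eta_\infty(\theta)/\rho$. By \eqref{cyl},
$$
\eta_\infty''+3\cot\theta\,\eta_\infty'-2\eta_\infty=0 .
$$
The solutions which are regular at $\theta=0$ are the multiples of $1/(1+\cos\theta)$. Consequently, for some $A>0$,
$$
\Delta_{\mathbb S}V_\infty+4V_\infty=\frac{A}{1+\cos\theta}\,\chi_{\{\theta<\theta_0\}}\qquad\text{on }\mathbb S^4 .
$$
The function $\cos\theta$ lies in the kernel of $\Delta_{\mathbb S}+4$, so it is orthogonal to the right side:
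$$
0=\int_0^{\theta_0}\frac{\cos\theta\,\sin^3\theta}{1+\cos\theta}\,d\theta=\frac16(1-\cos\theta_0)^2(1+2\cos\theta_0).
$$
Since $\theta_0\ge\pi/2$, we get $\theta_0=2\pi/3$, that is, $\kappa=\sqrt3$. Hence $f(L-\lambda_k)/\lambda_k=f_k(-1)\to\sqrt3$ along the subsequence. The sequence $\lambda_k$ was arbitrary, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALT} A. Alvino, P.-L. Lions \& G. Trombetti, {\em Comparison results for elliptic and parabolic equations via symmetrization: a new approach}. Differential Integral Equations {\bf 4}, 25--50 (1991).
\bibitem{AG} D.H. Armitage \& S.J. Gardiner, {\em Classical Potential Theory}. Springer (2001).
\bibitem{Bou} J.-M. Bourot, {\em On the numerical computation of the optimum profile in Stokes flow}. J. Fluid Mech. {\bf 65}, 513--515 (1974).
\bibitem{Caf} L.A. Caffarelli, {\em The obstacle problem revisited}. J. Fourier Anal. Appl. {\bf 4}, 383--402 (1998).
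\bibitem{CFP} M. Carozza, I. Fonseca \& A. Passarelli di Napoli, {\em Regularity results for an optimal design problem with a volume constraint}. ESAIM Control Optim. Calc. Var. {\bf 20}, 460--487 (2014).
\bibitem{DHN} G. De Philippis, J. Hirsch \& M. Nahon, {\em Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}. arXiv:2609.12180 (2026).
\bibitem{DKV} S. Dipierro, A. Karakhanyan \& E. Valdinoci, {\em A free boundary problem driven by the biharmonic operator}. Pure Appl. Anal. {\bf 2}, 875--942 (2020).
\bibitem{EF} L. Esposito \& N. Fusco, {\em A remark on a free interface problem with volume constraint}. J. Convex Anal. {\bf 18}, 417--426 (2011).
\bibitem{FGS} M. Focardi, M.S. Gelli \& E. Spadaro, {\em Monotonicity formulas for obstacle problems with Lipschitz coefficients}. Calc. Var. Partial Differential Equations {\bf 54}, 1547--1573 (2015).
\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen \& O. Martio, {\em Nonlinear Potential Theory of Degenerate Elliptic Equations}. Oxford University Press (1993).
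\bibitem{KN} D. Kinderlehrer \& L. Nirenberg, {\em Regularity in free boundary problems}. Ann. Scuola Norm. Sup. Pisa (4) {\bf 4}, 373--391 (1977).
\bibitem{LN} J. Lamboley \& M. Nahon, {\em Boundary regularity of a fourth order Alt--Caffarelli problem and applications to the minimization of the critical buckling load}. arXiv:2512.18626 (2025).
\bibitem{PP} L.E. Payne \& W.H. Pell, {\em The Stokes flow problem for a class of axially symmetric bodies}. J. Fluid Mech. {\bf 7}, 529--549 (1960).
\bibitem{Pir} O. Pironneau, {\em On optimum profiles in Stokes flow}. J. Fluid Mech. {\bf 59}, 117--128 (1973).
\bibitem{Ric} S. Richardson, {\em Optimum profiles in two-dimensional Stokes flow}. Proc. Roy. Soc. London A {\bf 450}, 603--622 (1995).
\bibitem{W} G.S. Weiss, {\em Partial regularity for a minimum problem with free boundary}. J. Geom. Anal. {\bf 9}, 317--326 (1999).
\end{thebibliography}
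\end{document}
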